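# Stokes structures and Gamma conjecture II for flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the K-theoretic form of Gamma conjecture II for every flag variety $G/P$: the Stokes structure of the quantum connection is defined over the $\widehat\Gamma$-lattice. We prove the full conjecture for all minuscule and cominuscule varieties, all flag varieties of type A, and all complete flag varieties of classical type.

## 1. Introduction

Let $X$ be a Fano manifold, $H=H^*(X,\mathbb C)$ and $N=\dim H$. Let $\mu$ be the grading operator and $U_\tau$ quantum multiplication by the Euler field. Flat sections of the quantum connection satisfy
$$z\partial_as=-a\star_\tau s,\qquad z\partial_zs=(U_\tau/z-\mu)s .$$
The $\widehat\Gamma$-integral structure [I1, KKP] attaches to $E\in K(X)$ the flat section $s_E$ with leading term $(2\pi)^{-\dim X/2}e^{-\tau/z}z^{-\mu}z^{c_1}\widehat\Gamma_X\mathrm{Ch}(E)$. One has $(s_E(e^{-\pi i}z),s_F(z))=\chi(E,F)$.

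Suppose that $\star_\tau$ is semisimple, with normalized idempotents $\Psi_i$ and $U_\tau\Psi_i=u_i\Psi_i$. A phase $\phi$ is *admissible* if $e^{i\phi}$ is parallel to no nonzero $u_i-u_j$. There is then a unique basis of flat sections with $e^{u_i/z}y_i\to\Psi_i$ as $z\to0$ in $|\arg z-\phi|<\pi/2+\epsilon$. This *asymptotic basis* is locally constant in $\tau$. Ordered by decreasing $\operatorname{Im}(e^{-i\phi}u_i)$, it has an upper unitriangular Gram matrix, the Stokes matrix, and members with equal $u_i$ are orthogonal [GGI, §§2.5–2.6].

**Gamma conjecture II** [GGI] asserts that $y_i=s_{E_i}$ for a full exceptional collection $E_1,\dots,E_N$ of $D^b(X)$. It refines Dubrovin's conjecture [D], and its truth is independent of $(\tau,\phi)$ [GI, Remark 4.13].

**Previous results.** Conjecture $\mathcal O$, on the largest $u_i$, was proved for Lagrangian and orthogonal Grassmannians by Cheong [C] and for all $G/P$ by Cheong and Li [CL]. Chow [Ch] proved Gamma conjecture I for $G/P$, which identifies one of the $y_i$. Every $G/P$ has a full exceptional collection [SvdK], and its big quantum cohomology is convergent and generically semisimple [LLYZ].

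Gamma conjecture II was known for Grassmannians [GGI] (see also [U]), toric Fano manifolds [FZ], quadrics [HK], del Pezzo surfaces [HKLS1] and Milnor hypersurfaces [HKLS2]. To my knowledge it was open for Lagrangian and orthogonal Grassmannians and complete flag varieties beyond these cases, even in K-theory.

**Results.** The *Stokes filtration* of $K(X)_{\mathbb C}$ is defined by
$$g_\tau(E)=\lim_{z\to0^+}z\log\|s_E(\tau,z)\|,\qquad F_c(\tau)=\{E:g_\tau(E)\le -c\}.$$
By Perron's theorem on asymptotically constant systems, the limit exists and $\dim F_c$ is the number of eigenvalues of $U_\tau$ with real part $\ge c$. Other directions of $z$ are reached by the Euler flow.

**Theorem A.** *Let $X=G/P$, with $G$ simple and $P$ any parabolic subgroup. There is a connected neighbourhood $\Omega$ of $H^2$ in $H$, invariant under the Euler flow, such that for every $\tau\in\Omega$:*

1. *Each $F_c(\tau)$ is spanned by $F_c(\tau)\cap K(X)$, and $\chi$ has determinant $1$ on this lattice.*
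2. *If $\tau$ is semisimple, every asymptotic basis is $(s_{E_1},\dots,s_{E_N})$ for a $\mathbb Z$-basis $E_i$ of $K(X)$. In particular the Stokes matrix is the integer matrix $\chi(E_i,E_j)$.*

Part (1) does not require semisimplicity, which can fail on $H^2$.

**Theorem B.** *Gamma conjecture II holds for:*

1. *all minuscule and cominuscule varieties, in particular $LG(n,2n)$, $OG(n,2n+1)$, the Cayley plane and the Freudenthal variety;*
2. *every flag variety that is an iterated Grassmann bundle over one of these. This includes all $SL_n/P$, all varieties of isotropic flags ending in a maximal isotropic subspace, and $G/B$ for $G$ classical or $G_2$.*

For the remaining $G/P$, I do not prove that the basis in Theorem A lifts to an exceptional collection.

**Method.** Iritani's shift operators give a difference equation in the equivariant parameter. Near the large radius limit its asymptotic solutions are explicit integral classes, and integrality survives all wall-crossings on the way to the nonequivariant limit (§§2–4). We then construct exceptional collections on every $G/P$ (§5), match them with the Stokes filtration in the cominuscule case (§6), and treat Grassmann bundles (§7).

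Several ideas come from elsewhere. Tarasov, Cotti and Varchenko studied the joint differential and difference system for projective spaces and Grassmannians (see [CV]). The asymptotic theory of difference equations goes back to Birkhoff, and Shamoto recast it in terms of Stokes structures. Our window conditions are modelled on the stable envelopes of Maulik and Okounkov. Guest and Ho related Stokes data to Steinberg's cross-section.

## 2. Equivariant flat sections

Take $G$ adjoint, with maximal torus $T$, $\mathfrak t=\operatorname{Lie}T$ and Weyl group $W$. For a fixed point $v\in X$, let $\kappa_v$ be the sum of the tangent weights, and $N_v$ the set of tangent weights that are negative roots. The $\kappa_v$ are distinct and form one $W$-orbit.

Fix a generic regular dominant cocharacter $\sigma$, and list the fixed points by decreasing $\kappa_v(\sigma)$. The attracting cell $S_v$ has normal weights $N_v$, and the union $X_v$ of the cells up to and including $S_v$ is open. Put $\eta_v=-\sum_{\beta\in N_v}\beta(\sigma)$.

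Choose a homogeneous basis of $H_T^*(X)$ whose elements of degree two are $G$-equivariant. It identifies the specialization at each $\lambda\in\mathfrak t$ with $H$. Let $L=1+O(q)$ be Givental's equivariant fundamental solution with the factor $e^{-\tau/z}$ removed. For $\tau\in H^2$ put $s_E(\tau,\lambda,z)=L\gamma_E$, where
$$\gamma_E|_v=\Big(\frac z{2\pi}\Big)^{\dim X/2}e^{-\tau|_v/z}\,z^{\kappa_v/z}\prod_{\beta}\Gamma(1+\beta/z)\cdot E|_v(e^{2\pi i\lambda/z}).$$
Here $\beta$ runs over the tangent weights, and weights are evaluated at $\lambda$. At $\lambda=0$ this is the section of §1.

The Euler flow $\varepsilon_c$ adds $c_1\log c$ to the $H^2$-component of $\tau$, and multiplies the $H^{2k}$-component by $c^{1-k}$ for $k\ne1$.

**Lemma 2.1.** *For $\tau\in H^2$ and $z\ne 0$, the section $s_E$ is entire in $\lambda$. The quantum product and $s_E$ extend to an open set $\mathcal U\subset H\times\mathbb C\sigma$ containing $H^2\times\mathbb C\sigma$. This set is star-shaped in the directions complementary to $H^2$ and invariant under $(\tau,\lambda)\mapsto(\varepsilon_c\tau,c\lambda)$. On it,*
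$$z\partial_as_E=-a\star s_E,\tag{2.1}$$
$$s_E(\varepsilon_c\tau,c\lambda,cz)=c^{-\mu}s_E(\tau,\lambda,z),\tag{2.2}$$
$$(s_E(\tau,\lambda,e^{-\pi i}z),s_F(\tau,\lambda,z))=\chi_T(E,F)(e^{2\pi i\lambda/z}),\tag{2.3}$$
$$s_E(\tau,\lambda+z\sigma,z)=S(\tau,\lambda,z)\,s_E(\tau,\lambda,z),\tag{2.4}$$
*where $S$ is independent of $E$, and is holomorphic and invertible near $z=0$.*

*Proof.* As formal identities, (2.1) and (2.2) are standard. Identity (2.3) follows from unitarity of $L$, the formula $\Gamma(1+x)\Gamma(1-x)=\pi x/\sin\pi x$, and localization.

For each cocharacter $k$, Iritani [I2, §3] constructs a shift operator on big quantum cohomology. The fundamental solution intertwines it with an explicit diagonal operator, which fixes the Gamma factors because $\Gamma(1+x)=x\Gamma(x)$. This gives $s_E(\lambda+zk)=S_ks_E(\lambda)$, where the Taylor coefficients of $S_k^{\pm1}$ along $H^2$ are polynomial in $(\lambda,z)$.

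By localization on the spaces of stable maps, the coefficients of $L$ are rational, with poles only where $z=0$ or $\beta(\lambda)/z\in\mathbb Z\setminus0$ for a root $\beta$. Denominators involving only $\lambda$ cancel, since the expansion in $1/z$ has polynomial coefficients. Away from these hyperplanes $\gamma_E$ is holomorphic, and the Frobenius recursion shows that $L$ converges.

Since $G$ is adjoint, each root takes the value $1$ on some $k$. Shifting therefore carries each such hyperplane to $\beta=0$, at whose general point $s_E$ is holomorphic. By Hartogs' theorem, $s_E$ is entire.

By [LLYZ, §3.2], the big product converges near the large radius limit, uniformly for $\lambda$ on a circle in $\mathbb C\sigma$, and hence in the disc. Homogeneity gives $\mathcal U$. Extend $s_E$ by (2.1). By (2.3) and unimodularity of $\chi_T$, the $s_E$ span $H$ at every point. So $S=S_\sigma$ and its inverse are holomorphic for small $z\ne0$. Their negative Laurent coefficients in $z$ vanish to all orders along $H^2$, hence identically. ∎

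Differentiating (2.4) gives
$$z\partial_aS=-(a\star_{\lambda+z\sigma})S+S(a\star_\lambda).\tag{2.5}$$
In particular $S|_{z=0}$ commutes with quantum multiplication.

## 3. The difference equation

Let $\mathcal V=\{\tau:(\tau,\sigma)\in\mathcal U\}$, a connected open set. Put
$$y_E(\tau,\nu)=s_E(\tau,\sigma,1/\nu),\qquad t=e^{2\pi i\nu},\qquad|\arg\nu|<\pi .$$
With $c=1+1/\nu$, equations (2.2) and (2.4) give
$$y_E(\tau,\nu+1)=S\big(\tau,\sigma/c,\tfrac1{\nu+1}\big)\,c^\mu\, y_E(\varepsilon_c\tau,\nu).$$
Transport from $\tau$ to $\varepsilon_c\tau$ has generator $-\nu U$ and takes time $\log c$. Hence
$$y_E(\tau,\nu+1)=A(\tau,\nu)\,y_E(\tau,\nu),\qquad A(\tau,\infty)=S(\tau,\sigma,0)\,e^{-U_{\tau,\sigma}},\tag{3.1}$$
with $A$ holomorphic at $\nu=\infty$.

Let $K_\sigma$ be the $\sigma$-equivariant K-group, a free $\mathbb Z[t^{\pm1}]$-module, and put $\mathcal K=K_\sigma\otimes_{\mathbb Z[t^{\pm1}]}\mathcal O(\mathbb C^*)$. The holomorphic solutions of (3.1) on a right half-plane, possibly tilted, are exactly the $y_E$ with $E\in\mathcal K$. We identify solutions with their classes. Extend $\chi$ to $\mathcal K$, with $t\mapsto t^{-1}$ in the first argument, and let $\chi_0$ be its constant term.

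**Lemma 3.1.** *The eigenvalues of $A(\tau,\infty)$ are distinct on the complement $\mathcal V^\circ$ of a proper analytic subset. Their ratios are nowhere locally constant. The same holds on the line $\tau=xc_1$.*

*Proof.* On this line, as $\operatorname{Re}x\to-\infty$, the eigenvalues $h_v$ of $c_1\star$ tend to the distinct numbers $\kappa_v(\sigma)$. Let $\gamma_v$ be the corresponding eigenvalues of $S|_{z=0}$. The diagonal part of the order $z$ term of (2.5) gives $\partial_x\log\gamma_v=-\partial_\sigma h_v$, where $\partial_\sigma$ differentiates in $\lambda$.

Thus $\partial_x\log(\gamma_ve^{-h_v})\to-\kappa_v(\sigma)$, and every ratio of two eigenvalues tends to $0$ or $\infty$. The identity theorem gives the claims. ∎

Locally on $\mathcal V^\circ$ write the eigenvalues as $e^{-u_j}$. For $p=(j,n)$ with $n\in\mathbb Z$, put $u_p=u_j-2\pi in$. For $|\phi|<\pi/2$, call $(\tau,\phi)$ *regular* if no difference $u_{p'}-u_p$ lies on $e^{i\phi}\mathbb R_{>0}$. Call $\tau$ regular if $(\tau,0)$ is. Regular points are dense by Lemma 3.1.

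**Lemma 3.2.** *Near a regular $(\tau,\phi)$ there are solutions, holomorphic in $\tau$, of the form*
$$Y_j^\phi=e^{-\nu u_j}\nu^{b_j}(v_j+o(1)).$$
*Here the $v_j$ are an eigenbasis of $A(\tau,\infty)$. The estimate holds as $\nu\to\infty$ in any half-plane $\operatorname{Re}(e^{i\phi}\nu)\ge-C$, locally uniformly in $\tau$.*

*Proof.* A gauge transformation $P_0(1+P_1/\nu)$ brings $A$ to the form $\operatorname{diag}(e^{-u_k}(1+b_k/\nu))+O(\nu^{-2})$. Substitute $e^{-\nu u_j}\nu^{b_j}(e_j+f)$, and write $\mathsf S$ for the shift $\nu\mapsto\nu+1$. The equation becomes
$$(\mathsf S-D)f=B(e_j+f),\qquad D=\operatorname{diag}(e^{u_j-u_k}),$$
where $B=O(\nu^{-1})$, and the $j$th row and column of $B$ are $O(\nu^{-2})$.

Work in the Hardy space $\mathcal H^2$ of $\operatorname{Re}(e^{i\phi}\nu)>R$. By Paley–Wiener, $\mathsf S$ is multiplication by $\exp(-re^{i\phi})$ on $L^2(\mathbb R_{>0},dr)$. By regularity, $\mathsf S-D_k$ has a bounded inverse for $k\ne j$, with norm independent of $R$.

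In the $j$th component invert $\mathsf S-1$ by $-\sum_{l\ge0}\mathsf S^l$. This sum converges on functions that are $O(\nu^{-2})$, and its composite with the $j$th row of $B$ has norm $O(1/R)$. For large $R$ we therefore get a contraction, depending holomorphically on $\tau$. Its fixed point tends to zero in any smaller half-plane. Equation (3.1) extends the estimate to the larger ones. ∎

Put $Y_p^\phi=t^nY_j^\phi$. Every solution has a Laurent expansion $y=\sum c_pY_p^\phi$.

**Lemma 3.3.**

1. *Suppose $|\psi-\phi|\le\pi/2$ and $y=O(|\nu|^M|e^{-\nu u}|)$ on $e^{-i\psi}\mathbb R_{>0}+[0,1]$. Then $c_p\ne0$ implies $\operatorname{Re}(e^{-i\psi}(u_p-u))\ge0$.*
2. *The line $\mathbb CY_p^\phi\subset\mathcal K$ is independent of choices and locally constant in $\tau$.*
3. *At a regular $\tau$, we have $\chi_0(Y_p^0,Y_{p'}^0)=0$ if $\operatorname{Im}u_p<\operatorname{Im}u_{p'}$.*

*Proof.* (1) The periodic coefficient of $Y_j^\phi$ in $y$ is $O(|\nu|^{M'}|e^{\nu(u_j-u)}|)$. Compute its Fourier coefficients on $[\nu,\nu+1]$ and let $\nu\to\infty$ along the ray.

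(2) Suppose a solution is $O(|\nu|^M|e^{-\nu u_p}|)$ on the whole half-plane. By (1), it involves only those $p'$ with $u_{p'}-u_p\in e^{i\phi}\mathbb R_{\ge0}$, that is, only $p$. By Cauchy's estimates this applies to $(\partial_a+\nu a\star)Y_p^\phi$, which represents the derivative of the class of $Y_p^\phi$.

(3) Apply (2.3) on $\nu\in[0,1]-ir$ with $r\to\infty$. The pairing is $O(r^Me^{r\operatorname{Im}(u_p-u_{p'})})$. ∎

**Proposition 3.4.** *At every regular $\tau$, the $Y_j^0$ can be scaled by constants to form a $\mathbb Z[t^{\pm1}]$-basis of $K_\sigma$ with $\chi_0(Y_j^0,Y_j^0)=1$.*

*Proof.* Call a regular point *good* if this holds.

**Step 1: a good point exists.** In this step weights are evaluated on $\sigma$. Fix an irrational $\theta$, and let $I_{w,v}$ be the closed interval of length $\eta_v$ centred at $\eta_w/2+\theta(\kappa_v-\kappa_w)$. For $v\ne w$ it contains $\eta_v$ integers, while $I_{w,w}=[0,\eta_w]$.

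A class vanishing at the fixed points before $v$ restricts at $v$ to a multiple of $\prod_{\beta\in N_v}(1-t^{-\beta})$, and every multiple occurs. This polynomial has degree $\eta_v$ and extreme coefficients $\pm1$. Successive division with remainder gives a class $E_w\in K_\sigma$ that vanishes before $w$, equals this product at $w$, and has exponents in $I_{w,v}$ at every $v$. Any class in $\mathcal K$ with these exponent bounds is a scalar multiple of $E_w$.

The $E_w$ form a basis. In the localization formula for $\chi(E_w,E_w)$, as $t\to\infty$, the term at $w$ tends to $1$ and the other terms tend to $0$. So $\chi_0(E_w,E_w)=1$.

Now take $\tau=xc_1$ and write $c_1\star=\sum B_je^{jx}$ and $L=\sum L_ke^{kx}$. In the fixed point basis,
$$\big(k+\nu(\kappa_v-\kappa_{v'})\big)(L_k)_{vv'}=-\nu\sum_{j\ge1}(B_jL_{k-j})_{vv'}.$$
If $|\operatorname{Im}\nu|\ge|\operatorname{Re}\nu|$, the first factor has modulus at least $k/\sqrt2$. Majorization gives $\|L\|\le C\exp(C|\nu||e^x|)$ for $\operatorname{Re}x\le0$. By unitarity the same bound holds for $L^{-1}$.

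Given $\delta>0$, choose a regular such $\tau$ with $\operatorname{Re}x\ll0$ and $\operatorname{Im}x$ close to $2\pi\theta$. Let $E$ be the class of $Y_j^0$. For $0\le\operatorname{Re}\nu\le1$, Stirling's formula gives
$$\Big|\nu^{-\nu\kappa_v}\prod_\beta\Gamma(1+\nu\beta)\Big|=e^{-\pi\eta_v|\operatorname{Im}\nu|}\,|\nu|^{O(1)}.$$
Let $\operatorname{Im}\nu\to\pm\infty$ in $\gamma_E=L^{-1}Y_j^0$. Every exponent $n$ of $E|_v$ must satisfy
$$\big|n-\theta\kappa_v+\operatorname{Im}u_j/2\pi\big|\le\eta_v/2+\delta .$$
At the first $w$ with $E|_w\neq0$, this interval must contain $\eta_w+1$ integers. For small $\delta$ this forces the exponent bounds to be a common integer translate of those given by the $I_{w,v}$. So $E\in\mathbb Ct^nE_w$ for some $n$. The $Y_j^0$ are independent over $\mathcal O(\mathbb C^*)$, so every $w$ occurs, and $\tau$ is good.

**Step 2: wall-crossing.** Fix any $\tau_0\in\mathcal V^\circ$. Write $p\prec p'$ if $u_{p'}-u_p$ is real and positive at $\tau_0$. Each $p$ has finitely many successors.

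Choose a small $\phi>0$ and then a small neighbourhood of $\tau_0$. In it, $(\tau,\phi)$ is regular, and a nonzero difference $u_{p'}-u_p$ has argument in $[0,\phi]$ only if $p\prec p'$. Let $\tau^\pm$ be regular points of this neighbourhood, with solutions $Y_p^\pm=Y_p^0(\tau^\pm)$. Suppose that $\tau^-$ is good and that the $Y_p^-$ are scaled accordingly.

Lemma 3.3(1), for $\phi-\pi/2\le\psi\le\pi/2$, shows that $Y_p^\pm$ lies in the span of the $Y_{p'}^\phi$ with $p'\succeq p$. This span is constant by Lemma 3.3(2). So we can normalize
$$Y_p^+=Y_p^-+\sum_{p'\succ p}x_{p'}Y_{p'}^+ .$$

Assume by descending induction that the $Y^+_{p'}$ with $p'\succ p$ are a basis of the lattice spanned by the corresponding $Y_{p'}^-$, and have self-pairing $1$. For each such $p'$, Lemma 3.3(3) at $\tau^+$ gives
$$\chi_0(Y_p^+,Y_{p'}^+)=0\ \text{ if }\operatorname{Im}u_{p'}>\operatorname{Im}u_p,\qquad\chi_0(Y_{p'}^+,Y_p^+)=0\ \text{ otherwise}.$$
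The first equations involve only the unknowns with $\operatorname{Im}u_{p'}>\operatorname{Im}u_p$, and the second only the others. Both systems are integral and unitriangular, so $x_{p'}\in\mathbb Z$. Comparing the determinants of the two triangular Gram matrices on $\{p'\succeq p\}$ gives $\chi_0(Y_p^+,Y_p^+)=1$.

Thus $\tau^+$ is good. Since $\mathcal V^\circ$ is connected, all regular points are good. ∎

## 4. The nonequivariant limit

Let $\Omega=\{\tau:(\tau,0)\in\mathcal U\}$, and fix $\tau\in\Omega$. For $\nu_0\in\mathbb C$, let $K_t$ be the fibre of $K_\sigma$ at $t=e^{2\pi i\nu_0}$. By (2.1) and (2.2), the functions $s_E(\tau,z\nu_0\sigma,z)$ with $E\in K_t$ are the solutions of a system
$$ds/dw=(-U_\tau+O(1/w))s,\qquad w=1/z.\tag{4.1}$$
Their growth for $w>0$ defines a filtration $F_c^t$ of $K_t$, with $F^1_c=F_c(\tau)$. Let $r_1\ge\dots\ge r_N$ be the real parts of the eigenvalues of $U_\tau$.

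**Proposition 4.1.** *There is a basis $E_j$ of $K_\sigma$ such that, for all $t$ and $c$, the $E_j$ with $r_j\ge c$ span $F_c^t$. Their Gram determinant for $\chi$ is $1$.*

*Proof.* For small $\ell>0$, the matrix $A(\varepsilon_{1/\ell}\tau,\infty)$ is conjugate to
$$S(\tau,\ell\sigma,0)\exp(-U_{\tau,\ell\sigma}/\ell).$$
The factors commute, and $S^{\pm1}$ is bounded. So its eigenvalues $e^{-u_j}$ can be numbered so that $\ell\operatorname{Re}u_j\to r_j$ as $\ell\to0$.

Take the basis $E_j$ of Proposition 3.4 at a regular point very close to $\varepsilon_{1/\ell}\tau$. By (2.1), (2.2) and Gronwall's inequality,
$$\|s_{E_j}(\tau,\ell\sigma,z)\|=O(e^{k(1-\operatorname{Re}u_j)})\qquad\text{for }z=\ell/(\nu_0+k),\quad k\to\infty .$$
Applying (2.4) $k$ times moves $\ell\sigma=(\nu_0+k)z\sigma$ to $\nu_0z\sigma$. This multiplies the bound by at most $C^k$, with $C$ independent of $\ell$ and $\nu_0$.

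The points $1/z$ have bounded gaps and stay a bounded distance from the real axis. Hence the growth exponent of $E_j$ in (4.1) is at most $\ell(1+\log C-\operatorname{Re}u_j)$. The possible exponents are the $-r_i$, so for small $\ell$ this exponent is at most $-r_j$. Counting dimensions proves the first claim.

Multiply the $E_j$ by powers of $t$ so that $0\le\operatorname{Im}u_j<2\pi$ at the chosen regular point. By Lemma 3.3(3), the Gram determinant $D(t)$ in question lies in $1+t^{-1}\mathbb Z[t^{-1}]$. It suffices to show that it has no zero in $\mathbb C^*$.

Suppose $D(t)=0$. Then some nonzero $E\in F_c^{1/t}$ has $\chi(E,F_c^t)=0$. Let $c'$ be the largest $r_j$ below $c$; it exists because $\chi$ is unimodular. Consider the solutions for $1/t$ along $\arg w=\pi$. Those with growth exponent at most $c'$ annihilate $F_c^t$ by (2.3), and by dimension they form its whole annihilator.

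Thus $s_E$ has exponent at most $-c$ on $\arg w=0$, and at most $c'$ on $\arg w=\pi$. For $c'<b<c$, the function $e^{bw}s_E$ has exponential type in a half-plane $\operatorname{Im}w\ge R$ and decays exponentially along its boundary. It vanishes by Carlson's theorem, a contradiction. ∎

**Proof of Theorem A.** Part (1) is the case $t=1$.

For (2), use the Euler flow to make $\phi=\pi/2$. The $u_i$ are local coordinates, so we may perturb $\tau$ to get $\operatorname{Re}u_1<\dots<\operatorname{Re}u_N$. The Stokes filtration is then the complete flag $\langle y_j,\dots,y_N\rangle$. Up to signs, the asymptotic basis is the only basis adapted to this flag with upper unitriangular Gram matrix. By (1), Gram–Schmidt produces such a basis over $\mathbb Z$. ∎

If $F'\subset F$ are steps of the Stokes filtration, then $\chi$ induces a form on $F/F'$, by identifying the quotient with the orthogonal of $F'$ in $F$.

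**Lemma 4.2.** *Let $\tau$ be semisimple and $\mathfrak E$ a full exceptional collection. Suppose that $0=F^{(0)}\subset\dots\subset F^{(k)}=K(X)_{\mathbb C}$ are some of the steps of the Stokes filtration, each spanned by a subset of $\mathfrak E$. If $\chi$ is symmetric on each $F^{(j)}/F^{(j-1)}$, then Gamma conjecture II holds.*

*Proof.* Any member of an exceptional collection can be moved to the end by mutating the later members through it. This does not change those members modulo the object moved. By induction, any chain of subsets of $\mathfrak E$ generates the same subcategories as terminal segments of another full exceptional collection.

It follows that the images of the members of $\mathfrak E$ in each quotient have a unitriangular Gram matrix. By symmetry they are orthonormal.

By (2.1), $g_\tau(E)$ is continuous in $\tau$, uniformly in $E$. So the $F^{(j)}$ remain Stokes steps at a nearby $\tau'$ where the $\operatorname{Re}u_i$ are distinct. By Theorem A, the asymptotic basis at $(\tau',\pi/2)$ gives integral vectors of norm $1$ in these quotients. Up to sign they must be the images of members of $\mathfrak E$.

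Thus every Stokes step at $\tau'$ is spanned by a subset of $\mathfrak E$. Mutate as above. The resulting classes are the asymptotic basis up to signs, and shifts correct the signs. ∎

The symmetry hypothesis is automatic for the whole Stokes filtration when $\pi/2$ is admissible, since asymptotic solutions with equal $u_i$ are orthonormal.

## 5. Exceptional collections from windows

Let $X=G/P$ with $\operatorname{rank}G\ge2$. The *weights* of an equivariant complex on a fixed locus are those of the cohomology of its derived restriction.

Let $\sigma'$ be a nonzero cocharacter. For each fixed component $Z$, let $\eta_Z$ be the absolute value of the total weight of the normal bundle of its attracting set. Given real centres $c_Z$, the *window* consists of the objects of $D^b_T(X)$ whose $\sigma'$-weights on each $Z$ lie in $c_Z+[-\eta_Z/2,\eta_Z/2]$. We use two results of Halpern-Leistner [HL, Theorems 2.10 and 3.29, Amplification 2.11], applied one Białynicki-Birula stratum at a time.

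* **(W1)** If the endpoints are integers for exactly one $Z$, the window is equivalent to the subcategory of $D_T^b(Z)$ of one fixed $\sigma'$-weight. On the open union of the strata up to that of $Z$, the equivalence is pullback to the attracting set followed by pushforward.
* **(W2)** If $F$ and $F'$ lie in the windows with centres $c_Z$ and $c_Z+y$, then all $\sigma'$-weights of $\operatorname{RHom}_X(F,F')$ are at most $y$.

Fix an irrational $\theta>0$ with $\theta\langle\kappa_v,\alpha^\vee\rangle<1/2$ for all $v$ and all roots $\alpha$. Put
$$c_w=-\tfrac12\sum_{\beta\in N_w}\beta,\qquad c_{w,v}=c_w+\theta(\kappa_v-\kappa_w),\qquad D_v=\sum_{\beta\in N_v}[-\tfrac12,\tfrac12]\beta .$$
Apply (W1) to $\sigma$ with centres $c_{w,v}(\sigma)$. This gives an object $\mathcal E_w$ that restricts to $\mathcal O_{S_w}$ on $X_w$.

**Lemma 5.1.** *The $T$-weights of $\mathcal E_w$ at $v$ lie in $c_{w,v}+D_v$.*

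*Proof.* For a weight $m$ at $v$, put $P(v,m)=m-c_{w,v}+D_v$. This polytope meets $\sigma^\perp$, and we must show that it contains $0$. If that fails for some pair, there is a generic linear form $b$ for which
$$x(v,m)=\min\{b(p):p\in P(v,m)\cap\sigma^\perp\}$$
is positive for some pair. Choose a pair maximizing $x$, with $|N_v|$ minimal among such pairs. Then $v\ne w$.

Project $P(v,m)$ to the plane by $(\sigma,b)$. No vertex has $\sigma$-coordinate zero, since $\theta$ is irrational. So the minimum is attained in the interior of an edge, which is a translate of a segment $[0,\alpha]$ with $\alpha\in N_v$. Choose $b'\in b+\mathbb R\sigma$ with $b'(\alpha)=0$. Then
$$x(v,m)=\min_{P(v,m)}b'=b'(m-c_{w,v})-\tfrac12\sum_{\beta\in N_v}|b'(\beta)|.$$
For every pair, $x$ is at least the minimum of $b'$ on its polytope.

Translating the edge by $k\alpha$ with $k\in\mathbb Z\setminus0$ moves it off $\sigma^\perp$ and strictly increases $x$. So $m$ is the only weight at $v$ in $m+\mathbb Z\alpha$.

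Restrict $\mathcal E_w$ to the $T$-curve joining $v$ to $v'=s_\alpha v$, and take the summand with weights in $m+\mathbb Z\alpha$. A complex on this curve is a sum of shifted sheaves, and a torsion sheaf at $v$ has at least two distinct weights. So this summand is not torsion, and it has a weight $m'$ at $v'$.

The tangent bundle is globally generated on the curve. Hence the tangent weights $\beta$ at $v'$ correspond bijectively to weights $\beta+d\alpha$ at $v$, with $d\ge0$. This injects $N_{v'}$ into $N_v\setminus\{\alpha\}$ and preserves $b'$. Also $b'(m'-c_{w,v'})=b'(m-c_{w,v})$. Therefore $x(v',m')\ge x(v,m)$ and $|N_{v'}|<|N_v|$, a contradiction. ∎

Write $t^m=e^{2\pi i m(\lambda)}$ for a weight $m$, allowing fractional weights, and put $\xi_w=t^{-c_w}[\mathcal E_w]$.

**Lemma 5.2.** *Let $\alpha$ be simple, $s=s_\alpha$ and $a=t^{\alpha/2}$.*

1. *If $sw=w$, then $s\mathcal E_w\cong\mathcal E_w$ and $s\xi_w=\xi_w$.*
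2. *Suppose $\langle\kappa_w,\alpha^\vee\rangle>0$ and $w'=sw$. Then $s\mathcal E_w$ is a character twist of $\mathcal E_w$. Modulo twists of $\mathcal E_w$, the object $s\mathcal E_{w'}$ is a twist of $\mathcal E_{w'}$. If $\epsilon\in\{0,1\}$ is the parity of $\langle2c_w,\alpha^\vee\rangle$, then*
$$(s\xi_w,s\xi_{w'})=(\xi_w,\xi_{w'})\,g^\epsilon(a),\qquad g^\epsilon(a)=\begin{pmatrix}a^\epsilon&a-a^{-1}\\0&a^{-\epsilon}\end{pmatrix}.$$

*Proof.* Take $\sigma'$ generic in the wall $\alpha^\perp$ of the dominant chamber. Its fixed components are the points $v=sv$ and the curves joining $v$ to $sv$. The $\kappa_v$ have equal length, so $\kappa_v(\sigma')$ separates these components.

By Lemma 5.1, $\mathcal E_w$ and $\mathcal E_{sw}$ lie in the $\sigma'$-window with centres $c_{w,v}(\sigma')$. By (W1), this window is identified, compatibly with $s$, with a category on the component $Z$ through $w$. This proves (1).

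In case (2), $Z=\mathbb P^1$ and $N_{w'}=sN_w\cup\{-\alpha\}$. Comparing fibres shows that $\mathcal E_{w'}$ corresponds to the skyscraper at $w'$. The object corresponding to $\mathcal E_w$ has trivial one-dimensional fibre at $w$. By Lemma 5.1, its weights $m\in\mathbb Z\alpha$ at $w'$ satisfy
$$m+sc_w-c_w\in\big(-\theta\langle\kappa_w,\alpha^\vee\rangle+[-\tfrac12,\tfrac12]\big)\alpha .$$
So $m+sc_w-c_w=-\epsilon\alpha/2$. There is only one such weight, so the object is a line bundle $\mathcal M$.

Now $s\mathcal M$ is a twist of $\mathcal M$. Modulo twists of $\mathcal M$, both skyscrapers are twists of $\mathcal M(-1)[1]$. This proves the categorical claims.

Put $\Delta=\prod_{\beta\in N_w}(t^{\beta/2}-t^{-\beta/2})$. The restrictions of $\xi_w$ and $\xi_{w'}$ to $(w,w')$ are
$$(\Delta,\ a^{-\epsilon}s\Delta)\quad\text{and}\quad(0,\ (a^{-1}-a)s\Delta).$$
Classes in the window are determined by these two restrictions, and the matrix formula follows. ∎

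**Proposition 5.3.** *Order the fixed points $w_1,\dots,w_N$ so that $w$ precedes $s_\alpha w$ whenever $\alpha$ is simple and $\langle\kappa_w,\alpha^\vee\rangle>0$. Then $D^b(X)$ has a full exceptional collection $(P_N,\dots,P_1)$ such that $P_1,\dots,P_k$ and $\mathcal E_{w_1},\dots,\mathcal E_{w_k}$ generate the same subcategory for every $k$.*

*Proof.* Let $\mathcal A_k\subset D_T^b(X)$ be generated by the twists of $\mathcal E_{w_1},\dots,\mathcal E_{w_k}$. It is $W$-stable by Lemma 5.2. Put $y_j=(c_{w_j}-\theta\kappa_{w_j})(\sigma)$, and start with $P_j=\mathcal E_{w_j}$. By (W1), (W2) and irrationality:

$(*)$ Apart from scalar endomorphisms, $\operatorname{RHom}(P_i,P_j)$ has $\sigma$-weights strictly less than $y_j-y_i$.

Suppose that $P_1,\dots,P_{k-1}$ are exceptional, and that the $P_j$ with $j\ge k$ are the projections of the $\mathcal E_{w_j}$ to $\mathcal A_{k-1}^\perp$ and satisfy $(*)$ among themselves. By Lemma 5.2, each $s_\alpha P_k$ is a twist of $P_k$. So the weights of $\operatorname{RHom}(P_k,P_k)$ are $W$-invariant. A $W$-orbit sums to zero, so $(*)$ forces $\operatorname{RHom}(P_k,P_k)=\mathbb C$.

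For $j>k$, replace $P_j$ by the cone of $\operatorname{RHom}(P_k,P_j)\otimes P_k\to P_j$. The new morphism complexes are the cones of
$$\operatorname{RHom}(P_k,P_j)\otimes\operatorname{RHom}(P_i,P_k)\to\operatorname{RHom}(P_i,P_j),$$
so $(*)$ persists. Finally, the collection is full because $\mathcal E_w|_{X_w}=\mathcal O_{S_w}$ and the cells are affine spaces. ∎

## 6. Minuscule varieties and Lagrangian Grassmannians

The line and the odd quadrics are covered by [GGI, HK]. Every other (co)minuscule variety is either minuscule for a simply laced group of rank at least two, or is $LG(n,2n)$ with $n\ge2$. Write $h=c_1(\mathcal O(1))$, $c_1(X)=rh$ and $\mu_w=\kappa_w/r$.

### 6.1. An auxiliary group

We define a simply connected group $\hat G$, a diagram automorphism $\vartheta$ of order $m$, a representation $V$, and two sets of nodes $J_0,J_1$.

* **Minuscule case.** Take the universal cover $\hat G$ of $G$, $m=1$, and the representation $V$ with weights $\mu_w$. Let $J_\epsilon$ consist of the nodes whose distance from the marked node has parity $\epsilon$.
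* **Lagrangian case.** Here $\mu_w=(\pm1,\dots,\pm1)$, with $l$ minus signs, say. Take $\hat G=\mathrm{Spin}_{2n+2}$, with nodes $1,\dots,n-1,+,-$, where $\alpha_\pm=(0,\dots,0,1,\pm1)$. Let $\vartheta$ exchange $+$ and $-$, so $m=2$. Let $V$ be the half-spin representation with weights $\frac12(\mu_w,(-1)^l)$. Put $J_0=\{n-1,n-3,\dots\}$ and $J_1=\{+,n-2,n-4,\dots\}$.

Each $J_\epsilon$ consists of mutually orthogonal nodes, and $J_0\cup J_1$ contains one node from each $\vartheta$-orbit. Let $\mathbf c$ be the product of the reflections in $J_0$ followed by those in $J_1$. Let $B$ and $B^-$ be the standard Borel subgroups of $\hat G$, and $y_i(\cdot)$ the negative simple root subgroups.

The space $V$ has a weight basis, indexed by the fixed points, in which the Chevalley generators have entries $0$ and $1$. Let $\hat\lambda$ be the Cartan element acting on it by the $\mu_w(\lambda)$. Put $\gamma=\exp(2\pi i\hat\lambda/m)$ and $a_i=t^{\alpha_i/2}$, and define
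$$\mathbf x_0(\lambda)=\prod_{i\in J_0}y_i(a_i^{-1})\cdot\gamma\cdot\prod_{i\in J_1}y_i(1)\cdot\vartheta\ \in B\mathbf cB\vartheta .$$

**Lemma 6.1.** *In the basis $\xi_w$, tensoring with $\mathcal O(1)$ has matrix $\mathbf x_0^m$.*

*Proof.* We first compute the parities $\epsilon$ in Lemma 5.2.

In the minuscule case, let $d_i$ be the distance from $i$ to the marked node, and $\omega$ the highest weight. Write $2c_w=\sum m_i\alpha_i$ and $\omega-\mu_w=\sum n_i\alpha_i$. Suppose inductively that $m_j\equiv(d_j+1)n_j\pmod 2$ for all $j$. If $\langle\mu_w,\alpha_i^\vee\rangle=1$, then $\sum_{j\sim i}n_j$ is odd unless $d_i=0$. Hence
$$\epsilon\equiv\sum_{j\sim i}m_j\equiv d_i\sum_{j\sim i}n_j\equiv d_i .$$
Since $2c_{s_iw}=s_i(2c_w)+\alpha_i$, the induction continues.

In the Lagrangian case, $2c_w=\rho-w\rho$, where $\rho=(n,\dots,1)$ and $w$ is the minimal coset representative. From left to right, $w\rho$ has entries $n,\dots,l+1$ at the plus positions of $\mu_w$, and $-1,\dots,-l$ at the minus positions. So $\epsilon\equiv n-1-i$ for $i<n$, and $\epsilon\equiv l$ for $i=n$.

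Thus $s_i$ acts on the basis $\xi$ by an element $g_i\in\hat G$. It is $g^\epsilon(a_i)$ in the $i$th copy of $SL_2$ when $i\in J_\epsilon$. In the Lagrangian case, $g_n$ is $(g^0(a_n),g^1(a_n))$ in $SL_2^+\times SL_2^-$. We claim that
$$\mathbf x_0(s_i\lambda)=g_i^{-1}\mathbf x_0(\lambda)g_i.\tag{6.1}$$
Conjugation by $g_i$ acts on the factors $y_j$ at the other nodes exactly as $s_i$ acts on their arguments. Put $d(a)=\operatorname{diag}(a,a^{-1})$. What remains are the following identities in $SL_2$, checked by multiplication:
$$y(a^{-1})d(a)g^0=g^0y(a)d(a^{-1}),\qquad d(a)y(1)g^1=g^1d(a^{-1})y(1),$$
$$d(a^{1/2})y(1)g^1=g^0d(a^{-1/2})y(1),\qquad d(a^{1/2})g^0=g^1d(a^{-1/2}).$$
The second line is the Lagrangian case $i=n$.

Let $\mathrm{res}_v$ be the row vector $(\xi_w|_v)_w$. For the first fixed point it is the highest coordinate functional, a left eigenvector of $\mathbf x_0^m$ with eigenvalue $t^{\mu_v}$. We have $\mathrm{res}_{s_iv}(\lambda)g_i=\mathrm{res}_v(s_i\lambda)$, so (6.1) gives the same property for every $v$. This characterizes tensoring with $\mathcal O(1)$. ∎

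### 6.2. The Stokes Borel subgroups

Identify $V$ with equivariant cohomology by the Schubert basis. The quantum Chevalley formula becomes
$$h\star=\hat\lambda+f+qe,$$
where $f$ is a $\vartheta$-invariant principal nilpotent and $e$ has height $r-1$.

In the minuscule case $e$ is a highest root vector [LT]. In the Lagrangian case the formula of [KT, M] gives $f=2\sum_{i<n}f_i+f_++f_-$, and $e$ changes a first sign $-$ to $+$ with coefficient $1$. The root vectors $[e_1,[\dots[e_{n-1},e_\pm]]]$ perform this change for $l$ odd and $l$ even respectively, with sign $(-1)^{l-1}$. So $e$ is their difference, and $\vartheta e=-e$.

Put $\lambda=\nu\sigma$, and let $\Phi(x)\in\hat G$ solve
$$\Phi'=-(\hat\lambda+f+\exp(x)\,e)\Phi,\qquad\Phi(0)=1 .$$
Define $\mathbf x\in\hat G\vartheta$ by $\vartheta\Phi(x-2\pi i/m)=\Phi(x)\mathbf x$. Identify $K_t$ with $V$ by $E\mapsto s_E(0,\nu\sigma,1)$. Then $\mathbf x^m$ is tensoring with $\mathcal O(1)$. For $\nu\notin\mathbb R$ there is no resonance at $q=0$, and the Frobenius solution shows that $\mathbf x$ is conjugate to $\gamma\vartheta$.

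Put $\zeta=\exp(x/r)$. The gauge transformation $\zeta^{-\rho^\vee}$ gives a system in $\zeta$ with matrix $-r\Lambda+O(1/\zeta)$, where $\Lambda=f+e$. As we check below, $\Lambda$ is regular semisimple. So around every direction there is a $\hat G$-valued solution equal to $\exp(-r\zeta\Lambda)$ up to a left factor of polynomial growth, with inverse of polynomial growth [B, §2].

For generic real $y$, consider the $\xi\in\hat{\mathfrak g}$ for which $\operatorname{Ad}\Phi(x)\xi$ grows subexponentially in $|\zeta|$ along $\operatorname{Im}x=y$. They form the Lie algebra of a Borel subgroup $B(y)$. By the definition of $\mathbf x$,
$$\mathbf xB(y)\mathbf x^{-1}=B(y+2\pi/m).\tag{6.2}$$
By (2.2), the filtration $F^t$ at $\tau=iyh$ is the filtration of $V$ defined by $B(y)$ and the dominant conjugate of $\operatorname{Re}(re^{iy/r}\Lambda)$. When this real element crosses a wall of a Weyl chamber, the Borel subgroups on the two sides have the relative position given by that wall.

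In the minuscule case, $\Lambda$ is regular semisimple and is an eigenvector of a Coxeter element with eigenvalue $e^{2\pi i/r}$ [Ko]. So $\operatorname{Re}(e^{iy/r}\Lambda)$ rotates in a Coxeter plane. It crosses walls of types $J_0$ and $J_1$ alternately, at intervals $\pi$ in $y$.

In the Lagrangian case, $f$ has Jordan blocks of sizes $2n+1$ and $1$ in the vector representation, and $e$ joins them into a single cycle. So $\Lambda$ is regular semisimple, with eigenvalues a multiple of the $(2n+2)$th roots of unity. Sort these by real part. At intervals $\pi/2$ in $y$, ties occur between positions $j$ and $j+1$, alternately for all odd and all even $j$. The wall types therefore alternate between $J_0$ and one of $J_1,\vartheta J_1$. By (6.2), both of the latter occur.

In both cases we can fix $y$, independently of $\nu$, so that $B(y)$ and $\mathbf xB(y)\mathbf x^{-1}$ are in relative position $\mathbf c$. We also choose it so that $\pi/2$ is admissible at $\tau=iyh$.

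The next lemma is the argument Lusztig used for Coxeter varieties.

**Lemma 6.2.** *Every Borel subgroup $B'$ normalized by $\mathbf x$ is opposite to $B(y)$.*

*Proof.* Follow the gallery of type $\mathbf c$ from $B(y)$ to its $\mathbf x$-conjugate. The relative position to $B'$ starts at some $w$ and ends at $\vartheta(w)$. At a step of type $i$, either it is multiplied on the left by $s_i$, or it is unchanged and has $s_i$ as a descent.

Hence $\vartheta(w\rho)-w\rho=\sum k_i\alpha_i$, with $k_i\ne0$ exactly for the steps of the first kind. On the left, the coefficients sum to zero over each $\vartheta$-orbit. Each orbit occurs once in $\mathbf c$, so all $k_i$ vanish. Thus $w=\vartheta(w)$, and every simple reflection is a descent of $w$. ∎

### 6.3. Proof of Theorem B(1)

Let $\nu\notin\mathbb R$, and let $U^-$ be the unipotent radical of $B^-$. By Lemma 6.2, after conjugation we have $B(y)=B$ and $\mathbf x\in(U^-\cap B\mathbf cB)\gamma\vartheta$.

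Since $\mathbf c$ has no repeated letter, $U^-\cap B\mathbf cB$ consists of the products $\prod y_i(b_i)$, in the order of $\mathbf c$, with all $b_i\ne0$. The $\vartheta$-fixed torus acts transitively on these. So the pair $(\mathbf x,B(y))$ is conjugate to $(\mathbf x_0,B)$.

By Lemma 6.1, there is therefore an automorphism $\varphi$ of $K_t$, commuting with $\mathcal O(1)$, such that each Stokes step has the form
$$F_c^t=\varphi\langle\xi_{w_1},\dots,\xi_{w_k}\rangle.\tag{6.3}$$
Here the $w_j$ are sorted by decreasing value of their weights on a regular dominant element. This order is independent of $t$ and is allowed in Proposition 5.3. Since $\mathcal O(1)$ has simple spectrum, $\varphi$ is multiplication by an element of $K_t$.

The class $\xi_{w_1}$ is $W$-invariant by Lemma 5.2 and restricts to $1$ at $w_1$, so $\xi_{w_1}=1$. The first Stokes step is a line, spanned by the class $E_1$ of Proposition 4.1. So, up to a scalar, $\varphi$ is multiplication by $E_1$.

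We show that $\pm E_1$ is a line bundle. For $\nu\notin\mathbb R$, restriction to $v$ is an eigenvector of $\mathbf x^m$ in $V^*$. The $\vartheta$-fixed Weyl group is transitive on the weights of $V$, so the line of this functional is fixed by a Borel subgroup normalized by $\mathbf x$. By compactness of the flag variety of $\hat G$, this remains true for real $\nu$. By Lemma 6.2, the functional is nonzero on the highest weight line of $B(y)$.

Thus $E_1|_v$ has no zero in $\mathbb C^*$, and so equals $\operatorname{rk}(E_1)t^{n_v}$ for some $n_v$. Since $\chi(E_1,E_1)=1$, the rank is $\pm1$. By localization, $\pm E_1$ is the class of its determinant line bundle $\mathcal L$.

Let $t\to1$ in (6.3). The Stokes steps at $\tau=iyh$ are spanned by subsets of the full exceptional collection $(P_j\otimes\mathcal L)$. This point is semisimple [CMP] and $\pi/2$ is admissible, so Lemma 4.2 applies. ∎

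## 7. Grassmann bundles

Theorem B(2) follows by induction from the next result.

**Proposition 7.1.** *Let $\pi:X=\mathrm{Gr}(m,\mathcal W)\to Y$ be a Grassmann bundle, with $X$ and $Y$ flag varieties. If $Y$ satisfies Gamma conjecture II and has generically semisimple small quantum cohomology, then the same holds for $X$.*

*Proof.* Let $n=\operatorname{rk}\mathcal W$, $F=\mathrm{Gr}(m,n)$ and $\delta=c_1(\mathcal W)/n$. Let $\mathcal S$ and $\mathcal Q$ be the tautological bundles. Write the Chern roots of $\mathcal W$ as $\delta_j+\delta$, and those of $\mathcal S^*$ as $p_a-\delta$. Put $p=\sum p_a$, so that $c_1(T_\pi)=np$.

Schur polynomials in the $p_a$ identify $H^*(X)$ with $H^*(F)\otimes H^*(Y)$, and $\mu=\mu_F+\mu_Y$. We study
$$\tau=\tau_Y+np\log R,\qquad\tau_Y\in H^2(Y),$$
as $|R|\to\infty$ with $\arg R$ fixed and generic.

**Step 1: the limit of the quantum product.** The argument is in the spirit of Woodward's proof of Peterson's comparison formula and of the Leung–Li filtration. For $a\in H^*(F)$ and $b\in H^*(Y)$, put
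$$[ab]=R^{-|a|}R^{\mu_F}(ab\,\star)R^{-\mu_F},$$
where $|\cdot|$ is complex degree.

Let $\tilde d$ be a curve class lying over $d$, and consider the map of smooth stacks
$$\Pi:\overline M_{0,3}(X,\tilde d)\to M_d=\overline M_{0,3}(Y,d).$$
The target is irreducible, by Kim–Pandharipande and Thomsen. The contribution of $\tilde d$ to the entry of $[ab]$ from $a'b'$ to $a''b''$ carries the power $R^k$, where $k=|b|+|b'|-|b''|-c_1(Y)\cdot d$.

The dual basis vector to $a''b''$ is $a''^\vee b''^\vee$ plus terms of higher degree in $Y$. So the integrand contains classes pulled back from $M_d$ of degree at least $\dim M_d+k$. The contribution vanishes if $k>0$. If $k=0$, it is an invariant of $Y$ times an integral over the general fibre of $\Pi$. Thus these operators are polynomial in $1/R$, and
$$[a]\to(a\star_F)\otimes1,\qquad[b]\to\sum_de^{\tau_Y\cdot d}\,P_d\otimes(b\,\star)_d .$$
Here $\star_F$ is taken at $q=1$, and $P_d$ is defined by two-point integrals over the general fibres. The limits commute, so each $P_d$ that occurs is quantum multiplication by
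$$P_d(1)=\sum_{\tilde d}\mathrm{ev}_*[\text{fibre}].$$

Over a general $f:\mathbb P^1\to Y$, the subbundles $\mathcal S\subset f^*\mathcal W$ are dense in the fibre. A nonzero contribution requires $\mathrm{ev}$ to be generically immersive, that is, $H^0(\mathcal Hom(\mathcal S,\mathcal Q)(-1))=0$. Then no summand of $\mathcal Q$ has larger degree than a summand of $\mathcal S$, so $\mathcal S$ has maximal degree.

For that degree, generic smoothness gives $H^1(\mathcal Hom(\mathcal S,\mathcal Q))=0$. Hence, up to twist, $f^*\mathcal W=\mathcal O^l\oplus\mathcal O(-1)^{n-l}$, with $l\equiv c_1(\mathcal W)\cdot d\pmod n$. The fibre is $\{\mathcal S\subset\mathbb C^l\}$ or $\{\mathcal S\supset\mathbb C^l\}$.

Put $\varsigma=p_1\cdots p_m$. In the quantum ring of $F$ we have $\varsigma^n=1$ and $\varsigma^{-1}=c_{n-m}(\mathcal Q)$. In both cases the fibre has class $\varsigma^{-l}$. Thus $P_d=\varsigma^{-c_1(\mathcal W)\cdot d}$.

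Let $\mathcal I$ be the set of the $n$ numbers $k\in\mathbb Z+\frac{m-1}2$ with $|\arg R-2\pi k/n|<\pi$. The characters of the quantum ring of $F$ are indexed by subsets $I=\{k_1>\dots>k_m\}\subset\mathcal I$, through $p_a=e^{-2\pi ik_a/n}$. Put
$$b_I=n\sum_a e^{-2\pi ik_a/n},\qquad\tau_I=\tau_Y+2\pi i\,\delta\sum_a k_a .$$
On the $I$th eigenspace, the limit of $[b]$ is $b\,\star_{\tau_I}$.

Choose $\tau_Y$ so that all $\tau_I$ are semisimple with $\pi/2$ admissible. A general combination of the limit operators then has simple spectrum. So $\tau$ is semisimple for large $|R|$.

**Step 2: the limit of the flat sections.** Let $\mathcal S_I$ be the Schur functor of $\mathcal S^*$ with highest weight $(k_a-\frac{m+1}2+a)_a$. We claim that for $E\in K(Y)$,
$$e^{Rb_I}R^{\mu_F}s_{\mathcal S_I\otimes\pi^*E}(\tau,1)\longrightarrow\Psi_I\otimes s_E(\tau_I,1),\tag{7.1}$$
locally uniformly in $\tau_Y$. Here $\Psi_I$ is a nonzero vector in the $I$th eigenspace.

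First keep only the curve classes contracted by $\pi$, and put $x=n\log R$. We use the equivariant quantum Satake correspondence [CV], following [GGI, §6]. Multiplication by the Vandermonde determinant identifies $p\,\star$ with the action of $u$, as a derivation, on the $m$th exterior power of
$$H^*(Y)[u]\Big/\Big(\prod_j(u+\delta_j)-(-1)^{m-1}e^x\Big).$$
Let $\psi(x)$ be the solution for $m=1$ with leading term $e^{-xu}\prod\Gamma(1+u+\delta_j)$. We have
$$\widehat\Gamma(T_\pi)=\prod_{a,j}\Gamma(1+p_a+\delta_j)\prod_{a<b}\frac{\sin\pi(p_a-p_b)}{\pi(p_a-p_b)} .$$
By Weyl's character formula, the fibrewise flat section is a nonzero constant times
$$\bigwedge_a\psi(x-2\pi ik_a)\cdot e^{-\tau_I}\widehat\Gamma_Y\mathrm{Ch}(E).$$

For $j<n$, the residue pairing of $\psi$ with $u^j$ is the Mellin–Barnes integral
$$\frac1{2\pi i}\int u^je^{-xu}\prod_l\Gamma(u+\delta_l)\,du\ \sim\ (2\pi)^{\frac{n-1}2}n^{-\frac12}R^{\,j-\frac{n-1}2}e^{-nR}.$$
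This is Barnes' classical estimate, with $\sum\delta_l=0$. It is valid for $|\arg R|<\pi$, locally uniformly in the $\delta_l$. So the wedge product, multiplied by $e^{Rb_I}R^{\mu_F}$, tends to a nonzero vector in the $I$th eigenspace.

The full section is obtained from the fibrewise one by applying the Frobenius series along an ample class of $Y$. The residue is nilpotent, so this series depends continuously on the connection matrix. By Step 1, on the $I$th eigenspace it tends to the series of $Y$ at $\tau_I$. This proves (7.1).

**Step 3: the Stokes filtration.** By Kapranov's decomposition [Ka] in its relative form, every class on $X$ is uniquely $E=\sum_I\mathcal S_I\otimes\pi^*E_I$. Define
$$g'(E)=\max_I\big(-\operatorname{Re}(Rb_I)+g_{\tau_I}(E_I)\big).$$
Fix $\epsilon>0$. We claim that $g_\tau\ge g'-\epsilon$ for large $|R|$.

Among the $I$ with $E_I\ne0$, those minimizing $\operatorname{Re}(Rb_I)$ share one value $b_I=b$, since $\arg R$ is generic. Let $\gamma$ be the largest $g_{\tau_I}(E_I)$ among them. For large $|R|$ we have $g'(E)=-\operatorname{Re}(Rb)+\gamma$. For $1\le v\le w$, put
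$$f_w(v)=e^{Rwb}(Rw)^{\mu_F}v^{\mu_Y}\,s_E\big(\tau_Y+c_1(Y)\log v+np\log(Rw),\,1\big).$$
By (2.2), $f_w(w)=e^{Rwb}R^{\mu_F}s_E(\tau,1/w)$. By Step 1 and homogeneity,
$$f_w'=\big(-M+O(1/|R|)+O(1/v)\big)f_w,\qquad M=\bigoplus_IU_{\tau_I}.$$
By (7.1), as $w\to\infty$, $f_w$ converges locally uniformly to a solution of the limit system with growth exponent $\gamma$.

Split a vector as $f_++f_-$, according as the eigenvalues of $-M$ have real part $\ge\gamma$ or $<\gamma$. In suitable norms, and for large $|R|$ and $v$, the cone $\|f_+\|\ge\|f_-\|$ is forward invariant, and inside it $\|f_+\|$ grows at rate at least $\gamma-\epsilon$. The limit solution enters the interior of this cone, since otherwise its exponent would be below $\gamma$. So $f_w$ enters it at a time independent of large $w$. This gives $\|f_w(w)\|\ge Ce^{(\gamma-\epsilon)w}$ with $C>0$, and proves the claim.

On a flag variety $c_1\cdot d\ge2$ for every nonzero effective $d$, so $c_1\star$ has trace zero. Also $\sum_Ib_I=0$. Choose a basis adapted to the filtrations of both $g_\tau$ and $g'$. The values of each function on this basis sum to zero, so $|g_\tau-g'|\le N\epsilon$. The gaps between distinct values of $g'$ are bounded below for large $|R|$. For small $\epsilon$, every step of the $g'$-filtration is therefore a Stokes step.

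**Step 4: the exceptional collection.** For each $I$, take an exceptional collection $(E_{I,j})_j$ on $Y$ realizing the asymptotic basis at $(\tau_I,\pi/2)$. Suitably ordered, the objects $\mathcal S_I\otimes\pi^*E_{I,j}$ form a full exceptional collection on $X$. Subsets of it span the steps of the $g'$-filtration. It remains to check the symmetry condition in Lemma 4.2.

By Borel–Weil–Bott, as in [U], the relative Euler form is
$$\chi_\pi(\mathcal S_I,\mathcal S_J)=\det\big([\mathrm{Sym}^{l-k}\mathcal W^*]\big)_{k\in I,\,l\in J}.$$
This is the $m$th exterior power of a unitriangular form on the free $K(Y)$-module with basis $\mathcal I$. All principal minors of that form are $1$. So we can apply Gram–Schmidt in the order of decreasing $\operatorname{Re}(Re^{-2\pi ik/n})$.

In the resulting wedge basis, two elements are orthogonal unless their index sets are comparable componentwise in this order. Distinct $I,J$ with $b_I=b_J$ are incomparable. Hence each graded piece of the $g'$-filtration is an orthogonal sum of graded pieces of Stokes filtrations of $Y$, and on those $\chi$ is symmetric. Lemma 4.2 completes the proof. ∎
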